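# Triangulation and shortest paths in simple polygons in near-linear time and constant workspace

Claude

*Autonomous unpublished manuscript*

**Abstract.** A simple polygon with $n$ vertices is given in read-only memory. We compute its vertical decomposition, a triangulation, and the shortest path between two interior points with $O(1)$ words of workspace. The time is $O(n\operatorname{polylog} n)$ in expectation, or $O(n^{1+\varepsilon})$ deterministically. The best previous bounds were $O(n^2)$ with $O(1)$ words and $O(n^2/s)$ with $O(s)$ words.

## 1. Introduction

**Model.** We use the model of Asano et al. [1]; see also the survey [6]. The vertices $v_0,\dots,v_{n-1}$ of a simple polygon $P$ are stored counterclockwise in a read-only array, and the output is a write-only stream. A word has $O(\log n)$ bits. Word operations and basic geometric predicates take constant time. As in [1], we assume general position: no three input points are collinear, and no two have the same $x$-coordinate. For shortest paths, this includes the two endpoints.

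**Previous results.**

- Asano, Mulzer, Rote and Wang [2] compute the vertical decomposition and shortest paths in $O(n^2)$ time with $O(1)$ words.
- Asano et al. [1] triangulate within the same bounds. With $O(s)$ words, they answer shortest-path queries in $O(n^2/s)$ time after $O(n^2)$ preprocessing. They ask whether a balanced cut can be found in subquadratic time.
- Har-Peled [3], for shortest paths, and Aronov et al. [4], for triangulation, obtain $O(n^2/s+n\operatorname{polylog}n)$ expected time with $O(s)$ words and no preprocessing.
- Oh and Ahn [5] obtain $O(n^2/s)$ deterministic time for all these problems. To our knowledge, this is the best previous bound.

In each of these bounds, the product of time and workspace is at least $n^2$. Better trade-offs were known in special cases, such as triangulating a monotone polygon [7, 8]. With unrestricted workspace, triangulation takes linear time [9, 10].

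**Theorem 1.** *With $O(1)$ words of workspace and no preprocessing, Las Vegas algorithms output*

1. *the vertical decomposition of $P$ in $O(n\log^3 n)$ expected time;*
2. *a triangulation of $P$ in $O(n\log^4 n)$ expected time;*
3. *the edges of the shortest path between two given interior points, in order, in $O(n\log^6 n)$ expected time.*

*For every fixed $\varepsilon>0$, all three problems can also be solved deterministically in $O(n^{1+\varepsilon})$ time with $O(1)$ words. All space bounds are worst-case.*

Keeping the most balanced diagonal seen in part 2 gives a balanced cut, which answers the question of [1]. Although they use constant workspace, the randomized algorithms beat $O(n^2/s)$ for all $s=o(n/\log^6 n)$. The deterministic ones do so for $s\le n^{1-\delta}$, for any fixed $\delta>0$. Our results concern simple polygons. We do not improve the bound of [1] for arbitrary plane straight-line graphs.

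**Method and credits.** Section 2 encodes vertical visibility as a word of parentheses and finds a position of minimum nesting depth in near-linear time. Using the visibility structure of a subchain to guide a search in a longer chain is an idea from Chazelle's algorithm [9], as is letting rays wrap around. We cannot store these structures, so we recompute the few parts needed. A random halving step, like the one in the product algorithm of Szabó and Welzl [11], makes this affordable.

Section 3 uses this search to move back and forth through the vertical decomposition with $O(\log n)$ bits of state. As in [5], we cut at regularly spaced vertices. As in [12], we join chains by vertical segments. Sections 4 and 5 solve triangulation and shortest paths using only this sequential access.

The only algorithm we use as a black box is due to Munro and Raman [13]. For fixed $\delta>0$, it selects an element of given rank among $M$ read-only elements in $O(M^{1+\delta})$ deterministic time with $O(1)$ words.

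We treat both versions together. Put $\lambda=\log^2 n$ in the randomized version, where all times are expected, and $\lambda=n^\varepsilon$ in the deterministic version.

## 2. Finding a position of minimum depth

### 2.1 Parenthesis words

A *walk* $Q$ is the sequence of directed segments around a bounded face of a connected plane straight-line graph, with the face on the left. An edge may occur twice, once in each direction. The *corners* of $Q$ are the vertices it visits, counted once per visit. We require that each vertical line contains $O(1)$ corners and that the $i$-th segment is accessible in constant time. The boundary $\partial P$ is an example.

The vertical lines through the corners cut the non-vertical segments into *atoms*, which are ordered along $Q$. We never list the atoms. A *gap* is a position between consecutive atoms, or at either end of the sequence. The $x$-coordinate $x(z)$ of a gap $z$ is that of a corner, so a gap can be stored as two indices. An atom is stored as an adjacent gap and a direction.

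An *interval* $C$ is a sequence of $|C|$ consecutive segments of $Q$. Its gaps run from the one before its first atom to the one after its last atom. An interval without atoms has a single gap.

Close every vertical line into a circle, so that the plane becomes a cylinder. From the midpoint of an atom $a$ of $C$, shoot a vertical ray into the left side of $a$, until it next meets a segment of $C$. If it arrives at the left side of an atom $a'$ of $C$, then $a'$ is the *$C$-partner* of $a$. Otherwise $a$ has no $C$-partner.

Partnership is symmetric, and partners cross the same slab in opposite directions. A partner is found in $O(|C|)$ time by one scan, shooting infinitesimally beside a gap.

**Lemma 2.** *Let $a<a'$ be $C$-partners.*

*(a) If both lie in an interval $B\subseteq C$, they are $B$-partners.*

*(b) Every atom strictly between them has a $C$-partner strictly between them.*

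*Proof.* Part (a) holds because removing segments cannot block a ray.

For (b), push $C$ slightly into the face. This gives a simple open curve $\gamma$ with the same partners. Embed the cylinder in the sphere. The ray from $a$ to $a'$ and the subcurve $\gamma[a,a']$ form a Jordan curve. Let $D$ be the side of it that lies to the left of $\gamma[a,a']$.

The ray is attached to the left of $\gamma$ at both ends. Hence the two remaining parts of $\gamma$ start outside $D$. They cannot cross the Jordan curve, so they avoid $D$.

The ray of an atom between $a$ and $a'$ starts into $D$ and cannot cross another vertical ray. It therefore ends on $\gamma[a,a']$, arriving from the left. ∎

Write ")" for an atom that has an earlier $C$-partner, and "(" for every other atom of $C$. By Lemma 2(b), partnership is exactly the usual matching of parentheses in this word. Some opening parentheses may be unmatched.

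Let $h_C(z)$ be the number of opening atoms minus the number of closing atoms of $C$ before the gap $z$. For an interval $B\subseteq C$, a gap of $B$ is **$C$-low in $B$** if it minimizes $h_C$ among the gaps of $B$.

Partners have opposite horizontal displacements, so two gaps separated by a balanced word have the same $x$-coordinate. In particular, *all $C$-low gaps in $B$ have the same $x$-coordinate.*

The *enclosing pair* $(\alpha,\alpha')$ of a gap $z$ in $C$ is defined as follows. The atom $\alpha$ is the last opening atom before $z$ that is not closed before $z$. The atom $\alpha'$ is its partner, or $+\infty$ if it has none. If there is no such $\alpha$, the pair is $(-\infty,+\infty)$.

All gaps between $\alpha$ and $\alpha'$ have $h_C\ge h_C(z)$. The gaps just before $\alpha$ and just after $\alpha'$, when these atoms exist, have $h_C=h_C(z)-1$. So, for a gap $z$ of $B$,

$$z\text{ is }C\text{-low in }B\iff \text{neither }\alpha\text{ nor }\alpha'\text{ is an atom of }B.\tag{1}$$

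Let $\rho(M)=M\log(2M)$ in the randomized version and $\rho(M)=M^{1+\varepsilon/2}$ in the deterministic version.

**Lemma 3.** *With $O(1)$ words we can find*

*(a) the enclosing pair of a gap in $C$, in $O(|C|)$ time;*

*(b) the unique $C$-low gap in a single segment of $C$, in $O(\rho(|C|))$ time.*

*Proof.* (a) While the atom before the current gap is closing, jump to the gap before its partner. This stops just after $\alpha$, or at the start of $C$ if $\alpha$ does not exist. One more shot gives $\alpha'$.

We claim that there are $O(1)$ jumps. All visited gaps have the same $x$-coordinate, so only $O(1)$ of them are at corners. Suppose that three consecutively visited gaps $z_1,z_2,z_3$ are all interior to segments. The two atoms next to $z_2$ shoot in the same direction, and they hit the segments through $z_1$ and $z_3$. These segments span both adjacent slabs and do not cross. So both rays hit the same segment, and $z_1=z_3$. This contradiction proves the claim.

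(b) Adjacent atoms of one segment lie in different slabs, so they are not partners. Hence "()" does not occur on a segment, and its word has the form $)\cdots)(\cdots($. The unique low gap is the switch between the two parts. It lies at the $x$-coordinate of a corner of $C$, since only there can the outcome of a shot change.

Given a candidate coordinate, two shots tell whether the switch is before it, at it, or after it. The randomized version repeatedly tests a uniformly random corner among those still possible, chosen by two scans. This takes $O(\log(2|C|))$ rounds in expectation. The deterministic version does binary search on ranks, using [13] with $\delta=\varepsilon/4$. ∎

### 2.2 The search

**Proposition 4.** *Let $Q$ be a walk with $m$ segments and let $B_0$ be an interval. A $Q$-low gap in $B_0$ can be found with $O(1)$ words in $O(m\log^2m)$ expected time, or in $O(m^{1+\varepsilon})$ deterministic time.*

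*Proof.* Pad $B_0$ with dummy segments, which have no atoms, until its length is a power of two. A *block* is an interval obtained from $B_0$ by repeated halving. Let $d=8$ in the randomized version and $d=\lceil3/\varepsilon\rceil$ in the deterministic version.

Both procedures below return a $C$-low gap in the block $B$. The initial call is Search$(Q,B_0)$.

**Low$(C,B,j)$**

1. If $j=0$ or $|B|=1$, return Search$(C,B)$.
2. Name the halves of $B$ as $B_1,B_2$ in random order. The deterministic version uses a fixed order.
3. Let $z=$ Low$(C,B_1,j-1)$. If test (1) shows that $z$ is $C$-low in $B$, return $z$.
4. Return Low$(C,B_2,j-1)$.

**Search$(C,B)$**

1. Set $F=\{B\}$.
2. While the blocks in $F$ have more than one segment, do the following round. For each half $b$ of each block in $F$, let $z_b=$ Low$(B,b,d)$. Note that the first argument is $B$. Compute the enclosing pair $(\alpha,\alpha')$ of $z_b$ in $C$.
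   - If neither atom lies in $B$, return $z_b$.
   - If only $\alpha$ lies in $B$, label $b$ *earlier*.
   - If only $\alpha'$ lies in $B$, label $b$ *later*.
   - If both lie in $B$, discard $b$.

   At the end of the round, replace $F$ by the last block labelled *later* and the first block labelled *earlier*, where these exist.
3. Apply Lemma 3(b) to the at most two segments in $F$. Return a resulting gap that is $C$-low in $B$.

*Correctness.* If a half of $B$ contains a $C$-low gap of $B$, then every gap that is $C$-low in that half is $C$-low in $B$. This justifies Low.

For Search, fix a $C$-low gap $z^*$ in $B$. We show that, until the procedure returns, $z^*$ is a gap of some block in $F$. Suppose that $z_b$ is not returned. Then all gaps between $\alpha$ and $\alpha'$ have $h_C\ge h_C(z_b)>h_C(z^*)$, so $z^*$ is not among them. Thus the label *earlier* implies $z^*<z_b$, and the label *later* implies $z^*>z_b$.

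Suppose that $b$ is discarded. By Lemma 2(a), $\alpha$ and $\alpha'$ are also $B$-partners. The gaps just outside this pair therefore have smaller $h_B$ than $z_b$. Since $z_b$ is $B$-low in $b$, neither atom lies in $b$. Hence all gaps of $b$ lie between $\alpha$ and $\alpha'$, and $z^*$ is not a gap of $b$.

So a half $b$ that contains $z^*$ receives a label. If the label is *later*, every subsequent block $b'$ has $z_{b'}\ge z^*$, and $b$ is the last block with this label. The other label is symmetric. In both cases $b$ stays in $F$. In step 3, $z^*$ is the unique low gap in its segment, so an answer is found.

*Time.* Let $S(M)$ be the maximum expected time that Search$(C,B)$ spends inside its calls to Low, over all instances with $|B|=M$. Put $S(M)=0$ for $M\le1$. By Lemma 3, the rest of Search takes $O(\rho(|C|))$ time.

Step 4 of Low is skipped whenever $B_1$ contains a $C$-low gap of $B$. With a random order, this has probability at least $1/2$. Hence Low$(C,B,d)$ makes at most $\beta^d$ calls to Search$(C,\cdot)$ in expectation, where $\beta=3/2$. In the deterministic version the same holds with $\beta=2$. Round $i$ of Search treats at most four blocks of size $M/2^i$. Therefore

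$$S(M)\le 4\beta^d\sum_{i\ge1}S\!\left(M/2^{i+d}\right)+O(\rho(M)\log M).$$

In the randomized version $4(3/4)^8<1/2$, so induction gives $S(M)=O(M\log^2M)$. In the deterministic version $4\cdot2^d\cdot2^{-d(1+\varepsilon)}\le1/2$, so induction gives $S(M)=O(M^{1+\varepsilon})$.

*Space.* The active call uses $O(1)$ words, including the position of its block. No suspended call holds a gap, because each returned gap is tested at once and then either passed on or forgotten.

A suspended call to Low needs $O(1)$ bits. Consider a call to Search$(C,B)$ suspended in round $i$. It stores $i$ in unary, $O(1)$ labels, and the positions of $O(1)$ blocks of size $|B|/2^i$ *relative to $B$*. This takes $O(i)$ bits, and the block of the next call is smaller by the factor $2^i$. The sum over the stack telescopes to $O(\log m)$ bits, which we pack into $O(1)$ words.

When a call resumes, its arguments $B$ and $C$ must be recovered. Each is either $Q$ or a block containing the block just finished. Their sizes are read from the top $O(\log(2|C|))$ bits of the stack, and the sizes determine the blocks. This cost is covered by the test that follows. ∎

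## 3. Sequential access to the vertical decomposition

### 3.1 A hierarchy of boundary pieces

Shift the indices so that $v_0$ is the leftmost vertex. For a vertex $v$, let $\sigma(v)$ be the maximal vertical segment in $P$ that contains $v$. Its *contacts* are its points on $\partial P$. These are $v$ itself and at most two points interior to edges.

The segments $\sigma(v)$ cut $P$ into trapezoids, some of which are triangles. Let $T$ be the tree whose nodes are the vertices of $P$ and whose edges are the trapezoids. The trapezoid between $\sigma(u)$ and $\sigma(w)$ joins $u$ and $w$. The degree of a node is its number of contacts.

Walking around $\partial P$ is an Euler tour of $T$. It visits a node at each contact, and it traverses each trapezoid once along its top and once along its bottom. We call these the two *sides* of the trapezoid. The stretches of $\partial P$ between consecutive contacts of $v$ correspond to the branches of $T$ at $v$.

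A *scale* is a number $g\in\{1,2,4,\dots,G\}$, where $G$ is the least power of two with $G\ge n$. At scale $g$ we use the following terms.

- The *terminals* are $v_0,v_g,v_{2g},\dots$. They cut $\partial P$ into closed *arcs* with at most $g$ edges each. For $g>1$, an arc consists of one or two arcs of scale $g/2$, its *halves*.
- A node is *marked* if it is a terminal, or if it has three branches that each contain a terminal. For a non-terminal, this says that its contacts lie in the interiors of three different arcs.
- Cutting $T$ at the marked nodes gives subtrees called *regions*. A region keeps its marked nodes as leaves.
- The contacts of the marked nodes cut $\partial P$ into *pieces*. Each piece lies in one arc and runs within one region.

The marked non-terminals are branching nodes of the subtree spanned by the terminals. So there are $O(n/g)$ marked nodes and $O(n/g)$ pieces.

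A region has at most two marked nodes. Otherwise the median of three of them would be an unmarked node with a marked node in each of three branches. But a branch that contains a marked node contains a terminal, so the median would be marked.

A region with one marked node has one piece. A region with two marked nodes $u,w$ has two pieces. If one runs from a contact $c$ of $u$ to a contact $c'$ of $w$, the other runs from the contact of $w$ preceding $c'$ to the contact of $u$ following $c$.

The *description* of a piece consists of its two endpoints, the marked nodes they belong to, and all contacts of these nodes. It takes $O(1)$ words and also determines the other piece of the region.

The *support* of a piece is the set of arcs that contain a contact of one of these marked nodes. It has at most eight arcs. It covers the pieces of the region, since each piece lies in an arc that contains its endpoints. Hence:

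> (∗) Every arc that contains a contact of any node of the region belongs to the support.

Nodes marked at scale $g$ are also marked at scale $g/2$. The pieces of all scales thus form an ordered tree $H$ under inclusion. Its root is the single piece of scale $G$. Its leaves are the sides of the trapezoids, in boundary order. By (∗), the support of a child consists of halves of arcs in the support of its parent.

### 3.2 Constantly many bits per level

Storing the descriptions along a path of $H$ would take $\Theta(\log n)$ words. The next lemma lets us replace each description by $O(1)$ bits.

**Lemma 5.** *Let $W$ be a set of at most 16 arcs of scale $g$. In $O(\lambda g)$ time and $O(1)$ words, we can compute a list $L_g(W)$ of $O(1)$ vertices that contains every marked node whose contacts all lie on $W$. The list does not depend on the random choices.*

*Proof.* We first build a walk $Q$. If $W$ covers $\partial P$, let $Q=\partial P$.

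Otherwise the union of $W$ consists of disjoint simple paths. Enclose them in an axis-parallel box. From the topmost vertex of each path, with ties broken by index, draw a vertical *connector* upward until it meets another path or the box. Each connector leads to the box or to a path with a higher top. The result is therefore the box with trees attached to its inside. Let $Q$ be the walk around its only bounded face, starting at a corner of the box.

Cut $Q$ at the endpoints of arcs and connectors and at the corners of the box. This gives $O(1)$ parts. Call a part a *run* if it follows an arc, forward or backward. The sequence of parts is computed in $O(g)$ time, takes $O(1)$ words, and gives constant-time access to the $O(g)$ segments of $Q$. Every vertical line contains $O(1)$ corners.

Let $L_g(W)$ contain the following vertices, sorted by index:

- the endpoints of the arcs of $W$;
- the starting vertices of the connectors;
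- for each run, the vertex of $W$ whose $x$-coordinate is that of the $Q$-low gaps in the run.

Proposition 4 gives the time and space bounds. The list is independent of the random choices, because all low gaps in a run have the same $x$-coordinate.

Now let $v$ be a marked node with all contacts on $W$. We may assume that $v$ is neither a terminal nor the start of a connector. Its three contacts are interior to three different arcs, and no connector meets $\sigma(v)$. Taken on the side facing the interior of $P$, the contacts are gaps $z_0<z_1<z_2$ of $Q$, interior to three different runs.

The three vertical chords of $P$ immediately beside $\sigma(v)$ are unobstructed in $Q$. They match the six atoms next to these gaps, and there is one chord for each pair of contacts. Since partners are properly nested, the word of $Q$ has the form

$$\cdots\ (\ z_0\ (\cdots)\ z_1\ (\cdots)\ z_2\ )\ \cdots$$

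Thus $z_1$ minimizes $h_Q$ between $z_0$ and $z_2$. Its run lies in this range, so $z_1$ is $Q$-low in its run. As $x(z_1)=x(v)$, the list contains $v$. ∎

**Lemma 6.** *Each piece of scale $g>1$ has $O(1)$ children. Their descriptions can be computed from its description in $O(\lambda g)$ time and $O(1)$ words.*

*Proof.* Let $W'$ be the set of halves of the arcs in the support. By (∗), $L_{g/2}(W')$ contains every node of the region that is marked at scale $g/2$.

The nodes of the region that are marked at scale $g$ are already known. Any other vertex is a node of the region exactly if it is interior to one of the region's pieces. Keep the listed vertices that pass this test. Find their contacts by shooting vertical rays against the support only, which is correct by (∗). The contacts tell which of these vertices are marked at scale $g/2$. Sorting the contacts of the marked nodes along the given piece yields its children. ∎

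Consider a non-root piece of scale $g$ with support $W$. Its *code* records:

- which halves of the parent's support form $W$;
- the ranks in $L_g(W)$ of its marked nodes;
- which of their contacts are its endpoints;
- its rank among its siblings, and the number of siblings.

A code has $O(1)$ bits. The codes of the children of a piece can be computed within the bounds of Lemma 6.

Conversely, suppose that we know the codes along the path from the root to a piece of scale $g$. Reading them from the root gives its support $W$ in $O(\log n)$ time. Lemma 5 then gives its marked nodes, and ray shots against $W$ give their contacts. So the description is recovered in $O(\lambda g)$ time.

### 3.3 A virtual tape

We define a read-only *tape*. It lists the descriptions of the leaves of $H$ in order, one per cell. Between two consecutive leaves whose lowest common ancestor has scale $g$, it has $g$ blank cells. By Lemma 6, its length is

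$$N=\sum_g O(n/g)\cdot g=O(n\log n).$$

A *tape algorithm* has $O(1)$ words, access to the input, and $O(1)$ heads on this tape. In one step a head can move by one cell in either direction.

**Proposition 7.** *A deterministic tape algorithm that takes $t$ steps can be simulated in $O(\lambda(n+t))$ time with $O(1)$ words.*

*Proof.* For each head, store the last leaf it visited, its offset from that leaf, and the codes along the path from the root to that leaf. The codes take $O(\log n)$ bits in total. Initialization takes $O(\lambda n)$ time.

When a head arrives at a new leaf, the sibling ranks give the lengths of the two adjacent blank stretches in $O(\log n)$ time. Subsequent moves take constant time each, until the head reaches a different leaf.

At that moment, let $g$ be the scale of the lowest common ancestor of the two leaves. Recover the description of this ancestor, and descend to the new leaf with Lemma 6, replacing the codes on the way. This takes $O(\lambda(g+g/2+\cdots))=O(\lambda g)$ time. The head has just crossed $g$ blank cells, and we charge the cost to those moves. ∎

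One pass over the tape outputs each trapezoid when its bottom side is read. This takes $O(\lambda n\log n)$ time and proves part 1 of Theorem 1.

Below, the *dyadic intervals* of a tape section of length $\ell$ are the intervals obtained from it by repeated halving. Their total length is $O(\ell\log\ell)$. Any two cells lie in different halves of exactly one dyadic interval.

## 4. Triangulation

We use the standard decomposition into mountains [1, 16] and triangulate each mountain by nearest lower neighbours, as in [7].

Split each trapezoid by the segment joining its two nodes. This gives one part, possibly degenerate, along each of its two sides. Fix an edge $e$ of $P$. The sides on $e$ form a section of the tape, and they yield the nodes $u_0,\dots,u_k$ visited along $e$. Here $u_0$ and $u_k$ are the endpoints of $e$.

If $k\ge2$, the parts along $e$ form the polygon $u_0u_1\cdots u_k$, called a *mountain*. Its chain is $x$-monotone and lies on one side of the base $e$. The mountains tile $P$.

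Associate $u_i$ with the cell of the $i$-th side, and $u_0$ with an extra cell in front. The *height* of $u_i$ is its vertical distance from $e$, with ties broken by index.

The highest of $u_1,\dots,u_{k-1}$ is a convex vertex, and cutting it off leaves a mountain or just the base. Repeating this defines a triangulation. It has one triangle $(l,u,r)$ for each inner vertex $u$, where $l$ and $r$ are the nearest lower vertices before and after $u$.

To list these triangles, process each dyadic interval $I$ of the section that has vertices in both halves.

1. Let $a$ be the last vertex of the first half and $b$ the first vertex of the second half.
2. If $a$ is higher than $b$, scan backward from $a$ to the first vertex $a'$ lower than $a$. Output $(a',a,b)$ and set $a:=a'$. If $b$ is higher, proceed symmetrically.
3. Repeat step 2 until a scan would leave $I$.

Consider a vertical line that separates the two halves. The current segment $ab$ is always an edge of the triangulation that crosses this line. The next triangle towards the base is created when the higher of $a,b$ is cut off, and this is the triangle output in step 2. The triangles crossing the line have nested index ranges. So we output exactly the triangles $(l,u,r)$ with $l$ and $r$ in different halves of $I$. Hence every triangle is output once.

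Processing $I$ takes $O(|I|)$ steps, for a total of $O(N\log N)$. By Proposition 7, the time is $O(\lambda n\log^2n)$. This proves part 2.

## 5. Shortest paths

### 5.1 Hulls on a tape

Part (a) of the next lemma uses the tandem scan of Pilz (see [8]) and of Abrahamsen and Walczak [14]. Part (c) is a constant-workspace form of the bridge-first recursion of Kirkpatrick and Seidel [15].

**Lemma 8.** *Suppose that some cells of a tape section of length $\ell$ hold points in general position, in increasing $x$-order. Let $A$ and $B$ be subsets of these points with constant-time membership tests. A tape algorithm can do the following.*

*(a) If $A$ and $B$ are nonempty and $A$ precedes $B$, find their common lower tangent, and a pair in $A\times B$ of maximum slope, in $O(\ell)$ steps.*

*(b) In general, find a pair of maximum slope among those $(a,b)\in A\times B$ with $a$ before $b$, in $O(\ell\log\ell)$ steps.*

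*(c) Report the edges of the lower convex hull of $A$ from left to right in $O(\ell\log^2\ell)$ steps.*

*Proof.* (a) For the tangent, start with the last point $a$ of $A$ and the first point $b$ of $B$. Scan outward from both at equal speed, each scan stopping at the end of the section. When a scan finds a point of its set strictly below the line $ab$, that point replaces $a$ or $b$. Both scans then restart from the current pair. Each replacement lowers the line over the range between the two points. So all points of $A\cup B$ between $a$ and $b$ stay on or above it. When both scans finish, $ab$ is the tangent.

For the maximum slope, start with the first point of $A$ and the last point of $B$, and scan inward. Look for a point of $A$ strictly below the line or a point of $B$ strictly above it. Each replacement lowers the line to the left of the new $a$ and raises it to the right of the new $b$. So points already passed stay on their correct side. At the end, $A$ is on or above the line and $B$ is on or below it, so the slope is maximum.

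In both cases, a round that ends in a replacement costs a constant times the distance by which $a$ or $b$ advances. The last round costs $O(\ell)$.

(b) For every dyadic interval, apply (a) to the points of $A$ in its first half and the points of $B$ in its second half. Keep the best pair.

(c) Traverse, depth first, the dyadic intervals that contain a vertex of the lower hull. Call such an interval *split* if both halves contain one. The hull edge between the halves of a split interval is its *bridge*. It is the common lower tangent of the points of $A$ in the two halves, so (a) computes it from the interval alone. For each ancestor of the current interval $I$, store one bit saying whether it is split.

The first hull vertex in $I$ is the right endpoint of the bridge of the lowest split ancestor that has $I$ in its second half. If there is no such ancestor, it is the first point of $A$. The last hull vertex in $I$ is found symmetrically. Recompute these two bridges. If the two vertices lie in the same half of $I$, descend into that half. Otherwise $I$ is split: visit its first half, report its bridge, and visit its second half. Stop at single cells.

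The bridge of an interval $J$ is recomputed only for descendants that contain one of its endpoints. There are at most two such descendants per level. Each recomputation takes $O(|J|)$ steps, including moving the heads there and back. The total is $\sum_J O(|J|\log\ell)=O(\ell\log^2\ell)$. ∎

### 5.2 Reduction to monotone parts

Let $\pi$ be the shortest path from $p$ to $q$. It is unique and polygonal, and its inner vertices are vertices of $P$ [17]. One pass over the tape finds the trapezoids containing $p$ and $q$. If they coincide, output the segment $pq$. Otherwise let

$$\Delta_0,\ w_1,\ \Delta_1,\ \dots,\ w_r,\ \Delta_r$$

be the path between them in $T$, with trapezoids $\Delta_i$ and nodes $w_i$.

The *gate* at $w_i$ is $\Delta_{i-1}\cap\Delta_i$. If the two trapezoids lie on the same side of $\sigma(w_i)$, the gate is the single point $w_i$, and we call $w_i$ a *turn*. Otherwise the gate is a vertical segment with $w_i$ as its upper or lower endpoint. We then call $w_i$ a *top* or *bottom* point, respectively.

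The path $\pi$ meets each segment $\sigma(w_i)$ in a connected set. By general position it has no vertical edge, so this set is one point. There $\pi$ passes from $\Delta_{i-1}$ to $\Delta_i$, so the point lies in the gate. Within each trapezoid $\pi$ is straight. Hence the inner vertices of $\pi$ are among the $w_i$, and the turns cut $\pi$ into strictly $x$-monotone *parts*.

Consider one part, reflected if necessary so that $x$ increases along it. It has two properties.

- **(F1)** Its top points lie on or above it, and its bottom points lie on or below it.
- **(F2)** Its slope strictly increases at each top point on it, and strictly decreases at each bottom point on it.

For (F2), general position forces a bend at such a point. A bend in the other direction could be shortened by moving the point of passage into the gate.

We can read the points $w_i$ from the tape. Fix one side of $\Delta_0$ and one side of $\Delta_r$, and read the tape from the first to the second, backward if necessary. This section is a walk in $T$ that uses each edge at most twice. Any other trapezoid lies on the path exactly if just one of its sides is in the section. These trapezoids appear in path order. The test takes constant time, because the description of a side determines the other side.

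The description of a side of $\Delta_i$ also gives $w_i$ and its type in constant time. Of the two nodes of $\Delta_i$, the node $w_i$ is the one whose contacts separate this side from the chosen side of $\Delta_0$ along $\partial P$. These two sides lie in two stretches between consecutive contacts of $w_i$. The vertical segments that join the ends of these stretches intersect in the gate.

We may therefore regard the section as listing $p,w_1,\dots,w_r,q$ with their types. We add one cell for $q$ and treat all other cells as blank. We process the parts in order, finding the end of each by a scan.

### 5.3 One monotone part

We identify points with their tape positions. Let $z$ be the end of the part. The algorithm alternates between *convex* and *concave* phases, starting with a convex one. A concave phase is the mirror image of a convex phase, with top and bottom exchanged, so we describe only the convex phase.

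The phase starts at a known vertex $a\ne z$ of $\pi$. During the phase, regard $a$ and $z$ as top points. Let $b$ be the first bottom point on $\pi$ after $a$, or $b=z$ if there is none. By (F1) and (F2), the path from $a$ to $b$ is the lower hull of $a$, $b$ and the top points between them. Once $b$ is known, we report this hull by Lemma 8(c). If $b\neq z$, the next phase starts at $b$.

It remains to find $b$. Call a position $J\in[a,z]$ *bad* if some bottom point lies vertically above an edge of the lower hull of the top points in $[a,J]$. If $J$ is bad, so is every later position. We test $J$ by running Lemma 8(c) while another head follows the reported edges and checks the bottom points.

No position $J\le b$ is bad. Indeed, $\pi$ is convex on $[a,b]$. By (F1), the hull therefore lies on or above $\pi$, while the bottom points lie on or below $\pi$. In particular, if $b=z$, no position is bad.

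Suppose that $b\ne z$. Let $t$ be the vertex of $\pi$ before $b$, and let $t'$ be the first top point on $\pi$ after $b$. Both are top points, possibly $t=a$ or $t'=z$.

**Claim.** *The first bad position $J$ exists and satisfies $b<J\le t'$. Among all pairs of a top point followed by a bottom point in $[a,J]$, the pair $(t,b)$ is the unique one of maximum slope.*

*Proof.* The path is concave on $[t,t']$ and bends strictly at $b$. So $b$ lies strictly above the segment $tt'$, and $t'$ is bad. This gives $b<J\le t'$.

By (F2), $tb$ is the unique edge of maximum slope of $\pi$ on $[a,t']$. Let $u$ be a top point and $w$ a later bottom point in $[a,J]$. By (F1), the slope of $uw$ is at most the average slope of $\pi$ between $x(u)$ and $x(w)$. This average is at most the slope of $tb$. Equality forces both $u$ and $w$ onto the segment $tb$, and then general position gives $(u,w)=(t,b)$. ∎

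We find the first bad position by doubling the distance from $a$, without going beyond $z$, and then using binary search. If $z$ is not bad, then $b=z$. Otherwise the claim and Lemma 8(b) give $b$.

Let $\ell$ be the length of $[a,t']$, or of $[a,z]$ if $b=z$. The phase makes $O(\log\ell)$ tests on sections of length $O(\ell)$, so it takes $O(\ell\log^3\ell)$ steps. The next phase ends exactly at $t'$. Hence the lengths $\ell$ sum to $O(N)$ over all phases and all parts.

The tape algorithm thus takes $O(N\log^3N)$ steps. By Proposition 7, it is simulated in $O(\lambda n\log^4n)$ time. This proves part 3.

Setting $\lambda=\log^2n$ gives the three expected bounds of Theorem 1. Running the deterministic version with $\varepsilon/2$ in place of $\varepsilon$ absorbs the logarithmic factors and gives $O(n^{1+\varepsilon})$. This completes the proof of Theorem 1. ∎
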